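\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\av}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

\begin{document}
\title[Bounded gaps between eigenvalues]{Smooth convex planar domains with bounded gaps between eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consecutive Laplace eigenvalues of a planar domain are, on average, a constant distance apart. A question from the theory of inertial manifolds asks whether arbitrarily large gaps must nevertheless occur. They do for the square, and both the Poisson and the random matrix models predict them. We answer the question in the negative. There are smooth strictly convex planar domains whose Dirichlet and Neumann spectra both have bounded gaps. Such domains are $C^1$-dense among smooth strictly convex domains, and they approximate the disc in $C^3$. The proof uses the Nash--Moser theorem and an Abel integral equation to build a billiard that acts as a rigid rotation on an annulus in phase space. It then quantizes the invariant circles.
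\end{abstract}
\maketitle

Let $\Omega\subset\R^2$ be a bounded domain with smooth boundary, and let
\[\la_1\le\la_2\le\la_3\le\cdots\]
be the eigenvalues of $-\Delta$ in $\Omega$, with the Dirichlet or the Neumann boundary condition. The Weyl law with sharp remainder (see Seeley \cite{Se}) reads
\begin{equation}\label{weyl}
\#\{j:\la_j\le\la\}=\frac{|\Omega|}{4\pi}\,\la+O(\la^{1/2}).
\end{equation}
So the mean gap $\la_{j+1}-\la_j$ is the constant $4\pi/|\Omega|$, while for an individual gap \eqref{weyl} gives only $O(\la_j^{1/2})$. We are concerned with the question whether
\begin{equation}\label{question}
\limsup_{j\to\infty}\,(\la_{j+1}-\la_j)=\infty
\end{equation}
holds for every such domain.

The question comes from the study of parabolic equations $\partial_tu=\Delta u+F(u)$. An inertial manifold, in the sense of Foias--Sell--Temam \cite{FST}, reduces the long-time dynamics to a finite system of ordinary differential equations. If $F$ has Lipschitz constant $L$ on $L^2(\Omega)$, such a manifold exists whenever the spectral gap condition
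\begin{equation}\label{sgc}
\la_{j+1}-\la_j>2L
\end{equation}
holds for some $j$. On an interval the gaps tend to infinity, and in dimension three or more the mean gap tends to zero. The plane is the borderline case, and there \eqref{question} is what makes the method work for every $L$. See Mallet-Paret--Sell \cite{MS} and the discussion of spectral gaps in the surveys of Zelik \cite{Z1}, \cite{Z2}.

The evidence has favored \eqref{question}. For the square the eigenvalues are proportional to sums of two squares, and Richards \cite{Ri} showed that gaps of size $c\log\la_j$ occur infinitely often. Unbounded gaps are predicted for typical integrable billiards by the conjecture of Berry--Tabor \cite{BT}, and for chaotic ones by that of Bohigas--Giannoni--Schmit \cite{BGS}. Without arithmetic structure, little has been proved. For instance, Aistleitner--Blomer--Radziwi\l\l\ \cite{ABR} showed that almost every flat two-torus has infinitely many gaps of at least $2.006$ times the mean. In the other direction, we know of no earlier example of a smooth planar domain for which \eqref{question} fails.

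Our main result provides such examples.

\begin{theorem}\label{thm}
Let $\Omega_0\subset\R^2$ be a bounded convex domain whose boundary is $C^\infty$ and has positive curvature. There are domains $\Omega$ of the same class, arbitrarily close to $\Omega_0$ in the $C^1$ topology, such that
\begin{equation}\label{main}
\sup_{j\ge1}\,(\la_{j+1}-\la_j)<\infty
\end{equation}
for both the Dirichlet and the Neumann eigenvalues of $\Omega$. If $\Omega_0$ is a disc or an ellipse, then $\Omega$ can be taken arbitrarily close to $\Omega_0$ in the $C^3$ topology.
\end{theorem}

By \eqref{weyl} the gaps cannot tend to zero, so \eqref{main} has the optimal order.

\begin{remark}
On these domains \eqref{sgc} fails for every $j$ once $L$ is large. Eden--Kalantarov--Zelik \cite{EKZ} used bounded gaps to construct semilinear parabolic equations without inertial manifolds, and Theorem \ref{thm} shows that the Laplacian of a smooth convex planar domain can have this property. Their nonlinearities are nonlocal. We make no claim about local reaction terms.
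\end{remark}

\begin{remark}
The construction is local. We produce two short arcs facing each other, and \eqref{main} holds for every smooth bounded domain that contains the region between them and has them as part of its boundary. The arcs are $C^\infty$. We do not obtain analytic examples, and we do not decide \eqref{question} for the disc itself.
\end{remark}

The mechanism behind \eqref{main} is familiar for harmonic oscillators. If $\vartheta$ is badly approximable, the numbers $n+m\vartheta$ with $m,n\ge0$ have gaps $O(1/k)$ at height $k$, so their squares have bounded gaps. See Berry--Tabor \cite{BT} and Bleher \cite{Bl}. Frequencies of this form appear, to first approximation, near a stable bouncing ball orbit (Keller--Rubinow \cite{KR}, Babich--Buldyrev \cite{BB}). However, bounded gaps require a positive proportion of the spectrum, and hence a region of positive volume in phase space. In such a region the rotation number normally varies from one invariant circle to the next, and this destroys the arithmetic pattern. We therefore need a billiard whose rotation number is exactly constant on an open set.

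Treschev \cite{Tr} found that a billiard map can be conjugate to a rigid rotation near a bouncing ball orbit at the level of formal power series, and Wang--Zhang \cite{WZ} proved Gevrey bounds for these series. Formal series do not suffice here. We solve the conjugacy equation exactly, in the $C^\infty$ category, on an annulus surrounding the orbit. The shape of the boundary is one of the unknowns. Its effect on the mean chord length along an invariant circle is an Abel transform, which can be inverted with a fixed loss of derivatives. We use the Lagrangian form of the equation as in Levi--Moser \cite{LM}, a counterterm as in Moser \cite{Mo}, and Hamilton's implicit function theorem \cite{Ha}. The convergence of Treschev's series is not addressed. The passage from invariant circles to eigenvalues follows the quasimode method of Keller--Rubinow \cite{KR}, Maslov \cite{MF}, Colin de Verdi\`ere \cite{CV} and Lazutkin \cite{La}.

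Section 1 derives Theorem \ref{thm} from two propositions. Section 2 proves the first, which constructs the billiard, and Section 3 proves the second, which locates eigenvalues. We write $\|\cdot\|_j$ for the $C^j$ norm, and $A\ls B$ if $A\le CB$ with $C$ independent of the frequency $k$ and the parameter $r$ introduced below.

\section{Proof of Theorem \ref{thm}}

Fix $\omega\in(0,\pi)$ such that $\vartheta=\omega/2\pi$ is badly approximable:
\begin{equation}\label{bad}
|q\vartheta-p|\ge c_0/q\qquad\text{for all integers } p \text{ and } q\ge1,
\end{equation}
with some $c_0>0$. Put $\kappa=1-\cos\omega$. The resulting values of $\kappa$ are dense in $(0,2)$.

Let $\T=\R/2\pi\Z$ and $\A=\T\times[1,2]$. For a function $f(\theta,r)$ on $\A$ we write
\[f^\pm(\theta,r)=f(\theta\pm\omega,r),\qquad \av f(r)=\frac1{2\pi}\int_\T f(\theta,r)\,d\theta.\]
Consider two mirrors $y=\pm Y(x)$. The distance from $(x,-Y(x))$ to $(x',Y(x'))$ is
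\[\cL(x,x')=\sqrt{(x-x')^2+(Y(x)+Y(x'))^2}.\]
A path that visits the mirrors alternately, at abscissas $x_i$, obeys the law of reflection exactly when $\cL_2(x_{i-1},x_i)+\cL_1(x_i,x_{i+1})=0$. Here the subscripts on $\cL$ denote partial derivatives.

\begin{proposition}\label{prop1}
For every small $\eps>0$ there are $w\in C^\infty([-3,3])$ and $u\in C^\infty(\A)$, with
\begin{equation}\label{close}
\|w\|_j+\|u-r\cos\theta\|_j\le C_j\eps^2,\qquad j=0,1,2,\dots,
\end{equation}
such that for the mirrors
\begin{equation}\label{mirror}
Y(x)=\tfrac12-\tfrac\kappa2x^2-\eps^2w(x/\eps),\qquad |x|\le3\eps,
\end{equation}
the function $x(\theta,r)=\eps u(\theta,r)$ satisfies
\begin{equation}\label{EL}
\cL_2(x^-,x)+\cL_1(x,x^+)=0\quad\text{on }\A.
\end{equation}
\end{proposition}

The point is that the rotation angle $\omega$ in \eqref{EL} is the same for all $r$. We call a smooth bounded domain \emph{admissible} if it contains
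\[\mathcal R=\{(x,y):|x|<\tfrac52\eps,\ |y|<Y(x)\}\]
and its boundary contains the two arcs $y=\pm Y(x)$, $|x|<\frac52\eps$.

\begin{proposition}\label{prop2}
Fix a small $\eps>0$, an admissible domain, and either boundary condition. There are constants $\ell>0$, $0<I_1<I_2$, $\alpha_0,\alpha_1\in\R$ and $k_0,C>0$ with the following property. If $m,n\in\Z$ and
\begin{equation}\label{kmn}
k=\frac{2\pi n+\omega m+\alpha_1}{\ell}\ge k_0,\qquad I_1k\le m+\alpha_0\le I_2k,
\end{equation}
then there is an eigenvalue $\la_j$ with $|\la_j-k^2|\le C$.
\end{proposition}

We also need a standard consequence of \eqref{bad}.

\begin{lemma}\label{dense}
As $m$ runs over any $M$ consecutive integers and $n$ over $\Z$, the numbers $n+m\vartheta$ come within $(1+c_0^{-1})/M$ of every real number.
\end{lemma}

\begin{proof}
Dirichlet's theorem gives coprime $p,q$ with $1\le q\le M$ and $|q\vartheta-p|\le1/M$. By \eqref{bad}, $q\ge c_0M$. For $0\le i<q$ we have $|i\vartheta-ip/q|\le 1/M$, and the numbers $ip/q$ run through all multiples of $1/q$ modulo one. Translating the range of $m$ only translates the set.
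\end{proof}

\noindent\textbf{Admissible domains have bounded gaps.}
Let $K$ be large. The integers $m$ with
\[I_1(K+1)\le m+\alpha_0\le I_2(K-1)\]
form a block of at least $(I_2-I_1)K/2$ consecutive integers. By Lemma \ref{dense} we can choose $m$ in this block, and $n\in\Z$, so that the number $k$ defined in \eqref{kmn} satisfies $|k-K|\le C'/K\le1$. Then both inequalities in \eqref{kmn} hold, and $|k^2-K^2|\le3C'$. Proposition \ref{prop2} gives an eigenvalue within $C+3C'$ of $K^2$. Since $K$ was any large number, \eqref{main} follows.

\medskip
\noindent\textbf{Construction of admissible domains.}
Suppose first that near $(0,\pm\frac12)$ the boundary of $\Omega_0$ is given by $y=\pm Y_\pm(x)$, where
\begin{equation}\label{germ}
Y_\pm(x)=\tfrac12-\tfrac\kappa2x^2+O(x^4).
\end{equation}
Take $\chi\in C_0^\infty((-3,3))$ equal to one on $[-\frac52,\frac52]$, and replace $Y_\pm$ by
\[Y_\pm+\chi(x/\eps)(Y-Y_\pm).\]
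By \eqref{close} and \eqref{mirror}, the $j$-th derivative of the added term is $O(\eps^{4-j})$ for $j\le3$. So the new domain is $O(\eps)$-close to $\Omega_0$ in $C^3$. For small $\eps$ it has positive curvature, and it is admissible.

Property \eqref{main} is invariant under similarities. The ellipse $2\kappa x^2+4y^2<1$ satisfies \eqref{germ}, and the allowed values of $\kappa$ are dense in $(0,2)$. This proves the assertion about ellipses and discs.

For a general $\Omega_0$, apply a similarity so that the segment joining $(0,\pm\frac12)$ is a diameter. Then $Y_\pm(0)=\frac12$, $Y_\pm'(0)=0$ and $Y_\pm''(0)<0$. For small $\delta>0$ choose a logarithmic cutoff $\chi_\delta\in C_0^\infty((-\delta,\delta))$, equal to one near zero, with $0\le\chi_\delta\le1$ and $|x\chi_\delta'|+|x^2\chi_\delta''|\le\delta$. Replace $Y_\pm$ by
\[Y_\pm+\chi_\delta\cdot\big(\tfrac12-\tfrac\kappa2x^2-Y_\pm\big).\]
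This changes the boundary by $O(\delta)$ in $C^1$. On $|x|<\delta$ the new second derivative is $(1-\chi_\delta)Y_\pm''-\chi_\delta\kappa+O(\delta)$, which is negative. Now \eqref{germ} holds, and the previous step applies. This proves Theorem \ref{thm}, given the two propositions. \qed

\section{Proof of Proposition \ref{prop1}}

\subsection{Two lemmas on tame maps}
We follow the terminology of Hamilton \cite{Ha}. A continuous map $P$ between spaces of smooth functions is \emph{tame} if locally $\|P(f)\|_j\le C_j(1+\|f\|_{j+d})$ for all $j$, with $d$ independent of $j$. It is \emph{smooth tame} if it is smooth and all its derivatives are tame. We use the following standard facts, for which see \cite[Part II]{Ha}.

The spaces $C^\infty(X)$, with $X$ a compact manifold with boundary, are tame Fr\'echet spaces. Compositions of smooth tame maps are smooth tame. Products, differentiation, integration, Seeley's linear extension operator, and substitution of one smooth map into another are smooth tame. So is the inversion of an embedding close to a given one, if the inverse is restricted to a fixed compact subset of the interior of the given image. Finally, if a smooth tame family of invertible linear maps has a continuous tame family of inverses, then the latter is smooth tame.

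\begin{lemma}[{Hamilton \cite[Theorem III.3.3.1]{Ha}}]\label{NM}
Let $\mathcal X,\mathcal Y$ be tame Fr\'echet spaces, and let $\Phi(f,t)\in\mathcal Y$ be smooth tame near $(f_0,0)\in\mathcal X\times\R$, with $\Phi(f_0,0)=0$. Suppose that there are smooth tame maps $\mathcal V(f,t)h$, linear in $h\in\mathcal Y$, and $\mathcal Q(f,t)\{h',h\}$, bilinear in $h',h\in\mathcal Y$, such that near $(f_0,0)$
\begin{equation}\label{approx}
D_f\Phi(f,t)\,\mathcal V(f,t)h=h+\mathcal Q(f,t)\{\Phi(f,t),h\}.
\end{equation}
Then there is a smooth curve $f(t)$, defined for small $|t|$, with $f(0)=f_0$ and $\Phi(f(t),t)=0$.
\end{lemma}

The next lemma lets us prescribe the averages of a boundary perturbation over a whole family of circles.

\begin{lemma}\label{abel}
For $(u,\gamma)$ in a neighborhood of $(r\cos\theta,2)$ in $C^\infty(\A)^2$, and for all $f\in C^\infty([1,2])$, the equation
\begin{equation}\label{abeleq}
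\av{\gamma\,w(u)}=f\quad\text{on }[1,2]
\end{equation}
has a solution $w\in C^\infty([-3,3])$ which is linear in $f$ and smooth tame in $(u,\gamma,f)$.
\end{lemma}

\begin{proof}
We look for $w$ in the space $\mathcal C$ of smooth functions on $(-\infty,3]$ that vanish on $(-\infty,\frac12]$. Using fixed linear extension operators, extend $u-r\cos\theta$, $\gamma-2$ and $f$ to $\frac14\le r\le4$, in such a way that $f=0$ for $r\le\frac34$.

\smallskip
\noindent\textbf{Step 1: a change of variables.}
Let $\theta_0(r)$ be the zero of $u_\theta(\cdot,r)$ near $0$, and let $\rho(r)=u(\theta_0(r),r)$. For $|\theta|\le2$ set
\[\sigma(\theta,r)=(\theta-\theta_0)\Big(-\int_0^1(1-s)\,u_{\theta\theta}\big(\theta_0+s(\theta-\theta_0),r\big)\,ds\Big)^{1/2}.\]
Taylor's formula gives $u=\rho-\sigma^2$. When $u=r\cos\theta$, the quantity under the root is $r(1-\cos\theta)/\theta^2>0$, and $(\sigma,\rho)=(\sqrt{2r}\sin\frac\theta2,r)$. Hence for nearby $u$ the map $(\theta,r)\mapsto(\sigma,\rho)$ is an embedding, and the interior of its image contains the compact convex set
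\[D=\{(\sigma,\rho):\tfrac12\le\rho\le3,\ \sigma^2\le\rho\}.\]
Let $H\in C^\infty(D)$ be the positive function $\gamma/(2\pi\sigma_\theta)$ in the new variables, and let $\tilde f(\rho)=f(r(\rho))$. Then $\tilde f\in\mathcal C$, and $H,\tilde f$ are smooth tame in $(u,\gamma,f)$.

For $1\le r\le2$ we have $u<0$ outside the preimage of $D$. Therefore \eqref{abeleq} follows if $w\in\mathcal C$ solves
\begin{equation}\label{abel2}
\mathcal Aw(\rho):=\int_{\sigma^2\le\rho}w(\rho-\sigma^2)H(\sigma,\rho)\,d\sigma=\tilde f(\rho),\qquad\tfrac12\le\rho\le3.
\end{equation}

\noindent\textbf{Step 2: reduction to an equation of the second kind.}
Define $\mathcal I:\mathcal C\to\mathcal C$ by $\mathcal Ig(\rho)=\int_\R g(\rho-s^2)\,ds$. It commutes with $\partial=d/d\rho$, and polar coordinates give $\partial\mathcal I^2=\pi$. So $\partial\mathcal I$ is injective on $\mathcal C$, and \eqref{abel2} is equivalent to $\partial\mathcal I\mathcal Aw=\partial\mathcal I\tilde f$. Again in polar coordinates,
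\[\mathcal I\mathcal Aw(\rho)=\int_0^{\rho-1/2}w(\rho-z)N(z,\rho)\,dz,\]
where
\[N(z,\rho)=\frac12\int_0^{2\pi}H(\sqrt z\cos\phi,\ \rho-z\sin^2\phi)\,d\phi.\]
Only values of $H$ on $D$ occur here. We have $N(z,\rho)=\tilde N(\sqrt z,\rho)$ with $\tilde N(s,\rho)$ smooth and even in $s$. Thus $N_z=\frac12\int_0^1\tilde N_{ss}(s\sqrt z,\rho)\,ds$. It follows that $R=N_z+N_\rho$ and all its $\rho$-derivatives are continuous, with
\begin{equation}\label{Rbound}
|\partial_\rho^jR|\le C_j\|H\|_{j+2}.
\end{equation}
No further derivatives in $z$ will be used. Differentiating in $\rho$ and integrating by parts in $z$, we see that \eqref{abel2} is equivalent to
\begin{equation}\label{volt}
\pi H(0,\rho)\,w(\rho)+\int_0^{\rho-1/2}R(z,\rho)\,w(\rho-z)\,dz=G(\rho),
\end{equation}
where $G=\partial\mathcal I\tilde f\in\mathcal C$.

\smallskip
\noindent\textbf{Step 3: tame estimates.}
Equation \eqref{volt} is a Volterra equation, and $H(0,\rho)$ is bounded below. Differentiating it produces no boundary terms, because elements of $\mathcal C$ are flat at $\frac12$. So $(w,w',\dots,w^{(j)})$ satisfies a triangular Volterra system. Successive approximations therefore converge in every $C^j$, and give a unique solution $w\in\mathcal C$.

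For $\|H\|_2$ bounded, \eqref{Rbound} and Gronwall's inequality yield
\[\|w\|_j\le C_j\Big(\|G\|_j+\sum_{i<j}\|H\|_{j-i+2}\|w\|_i\Big).\]
By induction and the interpolation inequalities for $C^j$ norms,
\[\|w\|_j\le C_j\big(\|G\|_j+\|H\|_{j+2}\|G\|_0\big).\]
Applied to the difference of two equations, this also shows that $w$ depends continuously on $(H,G)$. The left side of \eqref{volt} is bilinear and tame in $(H,w)$. Hence $w$ is smooth tame in $(H,G)$, and the lemma follows.
\end{proof}

\subsection{The rescaled equation}
Put $t=\eps^2$, $v(s)=\frac\kappa2s^2+w(s)$ and $\Sigma=v(s)+v(s')$. For the mirrors \eqref{mirror} we have $\cL(\eps s,\eps s')=1+tL(s,s')$, where
\[L(s,s')=\frac{(s-s')^2-2\Sigma+t\Sigma^2}{1+\sqrt{t(s-s')^2+(1-t\Sigma)^2}}.\]
This expression is smooth for $t$ in a full neighborhood of zero. Equation \eqref{EL} says that
\[E:=L_1(u,u^+)+L_2(u^-,u)\]
vanishes. When $t=0$ and $w=0$, we have $E=2u\cos\omega-u^+-u^-$, which is zero for $u=r\cos\theta$.

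Write $p=u_\theta$ and $q=u_r$. For any smooth function $F(s,s')$, translation invariance of the average gives
\begin{equation}\label{avid}
\begin{aligned}
\big\langle\big(F_1(u,u^+)+F_2(u^-,u)\big)\,p\big\rangle&=\av{\partial_\theta F(u,u^+)}=0,\\
\big\langle\big(F_1(u,u^+)+F_2(u^-,u)\big)\,q\big\rangle&=\partial_r\av{F(u,u^+)}.
\end{aligned}
\end{equation}
We add an unknown $\beta\in C^\infty([1,2])$ and consider the smooth tame map
\[\Phi(u,w,\beta;t)=E+\beta p\in C^\infty(\A)\]
near its zero $(r\cos\theta,0,0;0)$. By \eqref{avid}, $\av{Ep}=0$, and so
\begin{equation}\label{recover}
\beta=\frac{\av{\Phi p}}{\av{p^2}},\qquad E=\Phi-\frac{\av{\Phi p}}{\av{p^2}}\,p.
\end{equation}
In particular $\Phi=0$ implies $E=0$. By Lemma \ref{NM}, it remains to verify \eqref{approx}. The bounds \eqref{close} will then follow from the smooth dependence of the solution on $t$.

\subsection{An approximate right inverse}
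The derivative of $\Phi$ in the direction $(\dot u,\dot w,\dot\beta)$ is
\begin{equation}\label{lin}
\mathcal J\dot u+\mathcal B\dot w+\dot\beta p+\beta\dot u_\theta.
\end{equation}
Here, with $b=L_{12}(u,u^+)$,
\[\mathcal Jz=bz^++b^-z^-+\big(L_{11}(u,u^+)+L_{22}(u^-,u)\big)z,\]
and $\mathcal B\dot w=\dot L_1(u,u^+)+\dot L_2(u^-,u)$, where
\[\dot L(s,s')=-c(s,s')\big(\dot w(s)+\dot w(s')\big),\qquad c=\frac{1-t\Sigma}{1+tL}.\]
Let $h\in C^\infty(\A)$ be given.

\medskip
\noindent\textbf{Choice of $\dot\beta$ and $\dot w$.}
Set $\gamma=c(u,u^+)+c(u^-,u)$, which equals $2$ when $t=0$. By \eqref{avid},
\[\av{p\,\mathcal B\dot w}=0,\qquad\av{q\,\mathcal B\dot w}=-\partial_r\av{\gamma\,\dot w(u)}.\]
We take $\dot\beta=\av{hp}/\av{p^2}$, and use Lemma \ref{abel} to solve
\[\av{\gamma\,\dot w(u)}(r)=-\int_1^r\av{(h-\dot\beta p)q}(r')\,dr'.\]
Then $g=h-\mathcal B\dot w-\dot\beta p$ satisfies
\begin{equation}\label{orth}
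\av{gp}=\av{gq}=0.
\end{equation}

\noindent\textbf{Choice of $\dot u$.}
Let $\mathcal D$ be the Fourier multiplier in $\theta$ with symbol $(1-e^{-ij\omega})^{-1}$ for $j\ne0$, and $0$ for $j=0$. By \eqref{bad} the symbol is $O(|j|)$, so $\mathcal D$ is tame. Since $\omega$ does not depend on $r$, differentiating $E$ gives
\[\mathcal Jp=E_\theta,\qquad\mathcal Jq=E_r.\]
The Wronskian $W=b(pq^+-qp^+)$ satisfies $W-W^-=p\mathcal Jq-q\mathcal Jp$. Hence
\begin{equation}\label{wr}
W-\av W=\mathcal D(pE_r-qE_\theta).
\end{equation}
At the base point $W=-r\sin\omega$, so $\av W$ stays away from zero nearby.

Now we vary the constants. Put $P=\mathcal D(pg)$, $Q=\mathcal D(qg)$ and $z=Pq-Qp$. By \eqref{orth}, $P-P^-=pg$ and $Q-Q^-=qg$. Consequently $z=P^-q-Q^-p$ as well, and
\[z^+=Pq^+-Qp^+,\qquad z^-=Pq^--Qp^-+g(qp^--pq^-).\]
It follows that
\[\mathcal Jz=PE_r-QE_\theta+gW^-.\]
We take $\dot u=z/\av W$ and define $\mathcal Vh=(\dot u,\dot w,\dot\beta)$. This map is smooth tame and linear in $h$. By \eqref{lin} and \eqref{wr},
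\[D\Phi\,\mathcal Vh-h=\frac{PE_r-QE_\theta+g\,\big(\mathcal D(pE_r-qE_\theta)\big)^-}{\av W}+\beta\dot u_\theta.\]
The functions $g,P,Q,\dot u$ are linear in $h$, while \eqref{recover} expresses $E$ and $\beta$ linearly in $\Phi$. So the right side has the form $\mathcal Q\{\Phi,h\}$ with $\mathcal Q$ smooth tame. This is \eqref{approx}, and Proposition \ref{prop1} is proved. \qed

\section{Proof of Proposition \ref{prop2}}

From now on $\eps$ is small and fixed, and $k$ is large. All estimates are uniform in $r\in[1,2]$, which we usually omit from the notation. For $k$ as in \eqref{kmn}, we shall construct $\Psi\in C^\infty(\overline\Omega)$ satisfying the boundary condition, with
\begin{equation}\label{goal}
\|\Psi\|_{L^2(\Omega)}\gs1,\qquad\|(\Delta+k^2)\Psi\|_{L^2(\Omega)}\ls1.
\end{equation}
By the spectral theorem, this proves the proposition.

\subsection{WKB functions of one variable}
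We recall Maslov's canonical operator; see \cite{MF}, \cite{Du} or \cite[Chapter 8]{GS}. A \emph{marked curve} is an immersion $c=(c_1,c_2):\R\to\R^2$ together with a real function $S$ such that $S'=c_2c_1'$. An \emph{amplitude} is a function $a(\theta)$, possibly depending on $k$ and $r$, which is supported in a fixed compact set and has each derivative uniformly bounded.

If $a$ is supported in an interval where $c_1'\ne0$, we associate with it the function
\begin{equation}\label{chart1}
z\longmapsto e^{ikS(\theta)}|c_1'(\theta)|^{-1/2}a(\theta),\qquad z=c_1(\theta).
\end{equation}
If $a$ is supported in an interval where $c_2'\ne0$, we use instead
\begin{equation}\label{chart2}
z\longmapsto\Big(\frac k{2\pi}\Big)^{1/2}\int e^{ik(S+(z-c_1)c_2)}|c_2'|^{1/2}a\,d\theta.
\end{equation}
Where both apply, they agree to leading order up to an eighth root of unity, by stationary phase. Since the parameter line is simply connected, we can multiply the local formulas by such roots so that they agree on all overlaps. A partition of unity then defines a linear map $a\mapsto\cK_{c,S}\,a$ into the Schwartz space, with $\|\cK_{c,S}\,a\|_{L^2}\ls1$. We write
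\[f\equiv\cK_{c,S}\,a\]
if $f=\cK_{c,S}(a+k^{-1}a_1)+O(k^{-\infty})$ in the Schwartz topology, for some amplitude $a_1$.

\begin{lemma}\label{wkb}
Let $(c,S)$ and $(\tilde c,\tilde S)$ be marked curves.

\textup{(i)} If $\tilde c=c(\cdot+\theta_1)$ and $\tilde S=S(\cdot+\theta_1)+s$ for constants $\theta_1,s$, then
\[\cK_{\tilde c,\tilde S}\,a\equiv\mu\,e^{iks}\,\cK_{c,S}\big(a(\cdot-\theta_1)\big).\]

\textup{(ii)} Let $\varphi(x,\xi)$ be real and smooth on an open rectangle, with $\varphi_{x\xi}\neq0$. Let $B$ be smooth and compactly supported there, and put
\[Tf(x)=\Big(\frac k{2\pi}\Big)^{1/2}\int e^{ik\varphi(x,\xi)}B(x,\xi)f(\xi)\,d\xi.\]
Suppose that the points $(x,\xi)=(\tilde c_1(\theta),c_1(\theta))$ lie in the rectangle, and that at these points
\[c_2=-\varphi_\xi,\qquad\tilde c_2=\varphi_x,\qquad\tilde S=S+\varphi.\]
Then, with $B$ and $\varphi_{x\xi}$ evaluated at the same points,
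\[T\,\cK_{c,S}\,a\equiv\mu\,\cK_{\tilde c,\tilde S}\big(B|\varphi_{x\xi}|^{-1/2}a\big).\]

In each case $\mu$ is an eighth root of unity independent of $a$ and $k$. If the marked curves depend smoothly on $r\in[1,2]$, then the statements are uniform in $r$, and $\mu$ can be taken independent of $r$.
\end{lemma}

Part (i) says that the canonical operator is unique to leading order, up to a constant root of unity. Part (ii) is the symbol calculus for a Fourier integral operator acting on a Lagrangian distribution. Both are proved in the references above. For the normalization, note that when \eqref{chart1} is used on both curves, the total phase has second derivative
\[\varphi_{\xi\xi}+c_2'/c_1'=-\varphi_{x\xi}\,\tilde c_1'/c_1',\]
and stationary phase gives the stated amplitude. The factor $\mu$ is locally constant in $(\theta,r)$, and therefore constant.

\subsection{The rays and their actions}
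Let $x=x(\theta,r)$ be given by Proposition \ref{prop1}. The ray with parameter $\theta$ runs from $(x,-Y(x))$ to $(x^+,Y(x^+))$. Denote its unit direction by $(\xi,\eta)$, so that $\eta=\sqrt{1-\xi^2}$. It crosses the line $y=0$ at
\[X=x+Y(x)\xi/\eta=x^+-Y(x^+)\xi/\eta.\]
Put $\tau=-\cL_1(x,x^+)$. By \eqref{EL}, $\tau^+=\cL_2(x,x^+)$. Explicitly,
\begin{equation}\label{tang}
\tau=\xi-Y'(x)\eta,\qquad\tau^+=\xi+Y'(x^+)\eta.
\end{equation}
Let $\nu=(1+Y'(x)^2-\tau^2)^{1/2}$, which is close to one. Since $\xi^2+\eta^2=1$, \eqref{tang} gives
\begin{equation}\label{norm}
\nu=\eta+Y'(x)\xi,\qquad\nu^+=\eta-Y'(x^+)\xi.
\end{equation}

Consider the $2\pi$-periodic curves $c=(\xi,-X)$ and $\Gamma=(x,\tau)$. By \eqref{close}, up to errors $O(\eps^3)$ in $C^1$,
\begin{equation}\label{ell}
\begin{aligned}
c&=-\eps r\big(2\sin\tfrac\omega2\,\sin(\theta+\tfrac\omega2),\ \cos\tfrac\omega2\,\cos(\theta+\tfrac\omega2)\big),\\
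\Gamma&=\eps r\,(\cos\theta,\ -\sin\omega\,\sin\theta).
\end{aligned}
\end{equation}
In particular both are immersions. Define
\[S(\theta)=\int_0^\theta\tau x_\theta\,d\theta',\qquad I(r)=\av{\tau x_\theta},\qquad\ell=\av{\cL(x,x^+)}.\]
Then $S-I\theta$ is periodic, and $I(r)=\frac12\eps^2r^2\sin\omega+O(\eps^4)$. We set $I_1=I(1)$ and $I_2=I(2)$, so that $0<I_1<I_2$.

The key fact is that $\ell$ \emph{does not depend on} $r$. Indeed, by \eqref{EL},
\[\partial_r\ell=\big\langle\big(\cL_1(x,x^+)+\cL_2(x^-,x)\big)x_r\big\rangle=0.\]
Moreover $\partial_\theta\cL(x,x^+)=(\tau x_\theta)^+-\tau x_\theta$. So $S+\cL(x,x^+)-S^+$ is constant in $\theta$, and averaging shows that
\begin{equation}\label{action}
S+\cL(x,x^+)=S^++\ell-\omega I.
\end{equation}

Finally, with $x$ and $\xi$ regarded as independent variables, let
\[\varphi^{\rm b}(x,\xi)=x\xi-Y(x)\sqrt{1-\xi^2},\qquad\varphi^{\rm t}(x,\xi)=x\xi+Y(x)\sqrt{1-\xi^2}.\]
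Their mixed derivatives are close to one for $|x|<3\eps$, $|\xi|<\frac12$. Evaluate $\varphi^{\rm b}$ at $(x(\theta),\xi(\theta))$ and $\varphi^{\rm t}$ at $(x^+(\theta),\xi(\theta))$. From \eqref{tang} and \eqref{norm} we obtain
\begin{equation}\label{table}
\begin{gathered}
\varphi^{\rm b}_\xi=\varphi^{\rm t}_\xi=X,\qquad\varphi^{\rm b}_x=\tau,\qquad\varphi^{\rm t}_x=\tau^+,\\
\varphi^{\rm b}_{x\xi}=\nu/\eta,\qquad\varphi^{\rm t}_{x\xi}=\nu^+/\eta,\qquad\varphi^{\rm t}-\varphi^{\rm b}=\cL(x,x^+).
\end{gathered}
\end{equation}
The function $S_c=S-\varphi^{\rm b}$ has derivative $-X\xi_\theta$, so $(c,S_c)$ is a marked curve. We abbreviate $\cK=\cK_{\Gamma,S}$.

\subsection{Waves and their boundary values}
Fix $\chi\in C_0^\infty((-\frac12,\frac12))$ equal to one on $[-\frac14,\frac14]$. For an amplitude $a$, let $g_a=\cK_{c,S_c}\,a$ and
\[U_a(x,y)=\Big(\frac k{2\pi}\Big)^{1/2}\int e^{ik(x\xi+y\eta)}\,\eta^{-1/2}\chi(\xi)\,g_a(\xi)\,d\xi,\qquad\eta=\sqrt{1-\xi^2}.\]
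Put $\check U_a(x,y)=U_a(x,-y)$. Both functions are annihilated by $\Delta+k^2$. By Plancherel's theorem,
\begin{equation}\label{planch}
\|U_a(\cdot,y)\|_{L^2}+k^{-1}\|\partial_yU_a(\cdot,y)\|_{L^2}\ls1.
\end{equation}

If we insert \eqref{chart1} or \eqref{chart2} into the integral, the phase is stationary only when $(x,y)$ lies on the line through one of the rays. Within the strip $|y|\le\max Y$, these lines stay in $|x|\le2.1\eps$. So integration by parts gives, for all $\alpha$ and $N$,
\begin{equation}\label{tail}
|\partial^\alpha U_a(x,y)|\le C_{\alpha,N}\,k^{-N}(1+|x|)^{-N},\qquad|x|\ge2.2\eps,\ \ |y|\le\max Y.
\end{equation}
Fix $\psi\in C_0^\infty((-\frac52\eps,\frac52\eps))$ equal to one for $|x|\le2.3\eps$.

We treat the two boundary conditions together. On the upper mirror, set
\begin{align*}
\mathfrak bf(x)&=f(x,Y(x)),&d&=-\tfrac12&&\text{(Dirichlet)},\\
\mathfrak bf(x)&=(ik)^{-1}\big(f_y-Y'(x)f_x\big)(x,Y(x)),&d&=\tfrac12&&\text{(Neumann)}.
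\end{align*}
Then $\psi\,\mathfrak bU_a$ and $\psi\,\mathfrak b\check U_a$ are obtained from $g_a$ by operators as in Lemma \ref{wkb}(ii), with phases $\varphi^{\rm t}$ and $\varphi^{\rm b}$ respectively. In the Dirichlet case both have $B=\psi\chi\eta^{-1/2}$. In the Neumann case there are extra factors $\eta-Y'\xi$ and $-(\eta+Y'\xi)$, which equal $\nu^+$ and $-\nu$ on the curve by \eqref{norm}.

By \eqref{table} and \eqref{action}, the image marked curves are $(\Gamma^+,S^++\ell-\omega I)$ and $(\Gamma,S)$. Lemma \ref{wkb} therefore yields
\begin{align}
\psi\,\mathfrak bU_a&\equiv\mu_1\,e^{ik(\ell-\omega I)}\,\cK\big(\nu^d\,a(\cdot-\omega)\big),\label{in}\\
\psi\,\mathfrak b\check U_a&\equiv\mu_2\,\cK(\nu^da).\label{out}
\end{align}
Since $\Gamma$ is periodic and $S=S(\cdot+2\pi)-2\pi I$, Lemma \ref{wkb}(i) also gives
\begin{equation}\label{loop}
\cK a\equiv\mu_0\,e^{-2\pi ikI}\,\cK\big(a(\cdot-2\pi)\big).
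\end{equation}
The roots of unity $\mu_0,\mu_1,\mu_2$ do not depend on $a$, $k$ or $r$.

\subsection{The quasimodes}
Choose real $\alpha_0,\alpha_1$ with
\[e^{2\pi i\alpha_0}=\mu_0,\qquad e^{i(\alpha_1-\omega\alpha_0)}=-\mu_2/\mu_1,\]
and let $k,m,n$ satisfy \eqref{kmn}. By the intermediate value theorem there is $r\in[1,2]$ with $kI(r)=m+\alpha_0$. For this $r$,
\begin{equation}\label{BS}
\mu_0\,e^{-2\pi ikI}=1,\qquad\mu_1\,e^{ik(\ell-\omega I)}=-\mu_2.
\end{equation}

\noindent\textbf{Step 1: cancellation of the leading term.}
Suppose that an amplitude $f$ satisfies $\sum_{j\in\Z}f(\cdot+2\pi j)=0$. Then $F=\sum_{j\ge0}f(\cdot-2\pi j)$ is an amplitude, and $f=F-F(\cdot-2\pi)$. Hence $\cK f\equiv\cK0$, by \eqref{loop} and \eqref{BS}.

Now fix a smooth function $a$, compactly supported in $-\frac{3\pi}4<\theta+\frac\omega2<\frac{7\pi}4$, with $\sum_ja(\cdot+2\pi j)=1$. By \eqref{in}, \eqref{out} and \eqref{BS},
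\[\psi\,\mathfrak b(U_a+\check U_a)\equiv\mu_2\,\cK\big(\nu^d\,(a-a(\cdot-\omega))\big).\]
Since $\nu$ is periodic, the preceding observation applies to the right side. So for some amplitude $a_1$,
\[\psi\,\mathfrak b(U_a+\check U_a)=k^{-1}\cK a_1+O(k^{-\infty}).\]

\noindent\textbf{Step 2: the exact boundary condition.}
By \eqref{out}, the amplitude $\mu_2^{-1}\nu^{-d}a_1$ produces a downward wave with boundary value $\cK a_1$, up to a term $k^{-1}\cK a_2+O(k^{-\infty})$. Repeating this finitely many times, we find an amplitude $\tilde a$ such that
\begin{equation}\label{resid}
\big\|\psi\,\mathfrak b(U_a+\check U_a-k^{-1}\check U_{\tilde a})\big\|_{C^2}\ls k^{-3}.
\end{equation}
Take $\zeta\in C^\infty(\R)$ with $\zeta(y)=0$ for $y\le\frac14$ and $\zeta(y)=1$ for $y\ge\frac13$. On $\overline{\mathcal R}$ define
\[\Psi_0=\psi(x)\Big(U_a+\check U_a-k^{-1}\zeta(y)\check U_{\tilde a}-k^{-1}\zeta(-y)U_{\tilde a}\Big).\]
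This function is even in $y$. By \eqref{tail} and \eqref{resid}, $e=\mathfrak b\Psi_0$ is $O(k^{-3})$ in $C^2$, and it is supported in the support of $\psi$. Let
\[\Psi_1=e(x)\,\zeta(|y|)\qquad\text{or}\qquad\Psi_1=\frac{ik\,e(x)}{1+Y'(x)^2}\,\big(|y|-Y(x)\big)\,\zeta(|y|)\]
in the Dirichlet or the Neumann case respectively. Then $\mathfrak b\Psi_1=e$, and $\Psi_1=O(k^{-2})$ in $C^2$.

Thus $\Psi=\Psi_0-\Psi_1$ satisfies the boundary condition on the upper mirror, and by evenness on the lower one. It vanishes near the vertical sides of $\mathcal R$. Extended by zero, it belongs to $C^\infty(\overline\Omega)$ and satisfies the boundary condition on all of $\partial\Omega$.

\medskip
\noindent\textbf{Step 3: proof of \eqref{goal}.}
In $(\Delta+k^2)\Psi_0$, only terms containing a derivative of a cutoff survive. Those with a derivative of $\psi$ are $O(k^{-\infty})$, by \eqref{tail}. The others are
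\[-k^{-1}\psi\,\big(2\zeta'\,\partial_y\check U_{\tilde a}+\zeta''\,\check U_{\tilde a}\big)\]
and its reflection in $y$. These are bounded in $L^2$ by \eqref{planch}. Also $(\Delta+k^2)\Psi_1=O(1)$. This gives the second bound in \eqref{goal}.

For $|y|\le\frac14$ we have $\Psi=\psi(U_a+\check U_a)$. By \eqref{tail} and Plancherel's theorem,
\begin{align*}
\|\Psi\|_{L^2(\Omega)}^2&\ge\int_{-1/4}^{1/4}\int4\cos^2(ky\eta)\,\eta^{-1}|\chi g_a|^2\,d\xi\,dy-O(k^{-\infty})\\
&\ge\|\chi g_a\|_{L^2}^2-O(k^{-1}).
\end{align*}
By \eqref{ell}, the function $\xi(\theta)$ has exactly two zeros in the support of $a$, near $-\frac\omega2$ and $\pi-\frac\omega2$. They are simple, and $a=1$ near both. So on a small fixed interval about $\xi=0$, the function $g_a$ is, up to $O(k^{-1})$, a sum of two terms of the form \eqref{chart1} with unimodular coefficients. Their phases have derivatives $-X$ of opposite signs, bounded away from zero. The cross term in $\int|g_a|^2$ over this interval is therefore $O(k^{-1})$, and $\|\chi g_a\|_{L^2}\gs1$ for large $k$. This gives the first bound in \eqref{goal}, and Proposition \ref{prop2} is proved. \qed

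\end{document}
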